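# Adversarially Jammed Channels Whose Optimal Rate Has No Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** **Alice sends $n$ symbols to Bob over a fixed memoryless channel with finite alphabets. A jammer, James, sees her transmission and chooses the channel states under a single additive cost constraint. Alice and Bob share no key. We show that the best achievable rate need not converge as $n$ grows. For every $B>0$ there is such a channel on which, for all large $k$, the best rate at blocklength $2^{60k}$ exceeds the best rate at blocklength $\frac32\cdot2^{60k}$ by at least $B$ bits per channel use. Its optimistic and pessimistic capacities therefore differ. In coding-theoretic terms, there is a finite metric space for which the largest size of a code of length $n$ and minimum distance greater than $\Delta n$ has no exponential growth rate, for a whole interval of $\Delta$. The proof extracts from every nearly optimal code two almost commuting, expanding, approximate actions of $\mathrm{SL}_4(\mathbb F_{16}[T])$ on the coordinates. Such actions exist only when $n$ is close to a power of two.**

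## I. Introduction

Describing a channel by one number presupposes that the best rate at blocklength $n$ settles down as $n$ grows. Under random noise it does, because a good short code can be used repeatedly, with an outer code repairing the few blocks that fail. A jammer with a global budget defeats this argument, since he can spend the whole budget on some of the blocks. Even for a jammer who flips a fraction of the bits, convergence is, to our knowledge, unproved, and the rate is customarily defined by a limit superior.

Zhang, Bakshi and Jaggi [1] studied covert communication over a jammed binary channel and showed that a shared key is indispensable there. They proposed moving to general arbitrarily varying channels (AVCs) with constraints, and observed that the underlying non-covert theory is itself incomplete. This paper settles a basic question of that theory: without a key, must the optimal rate of a constrained AVC converge at all?

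The answer is no. The channel in our example is deterministic and does not depend on $n$. Nevertheless, its optimal rate depends on where $n$ lies between consecutive powers of two.

### A. Main contribution

1. Theorem 1 gives a finite metric space for which the rate of optimal codes oscillates with the blocklength, by any prescribed number of bits. This happens throughout an interval of relative distances, so it is not a boundary effect.
2. Theorem 2 gives an AVC with one linear state constraint whose optimistic capacity exceeds its pessimistic capacity. Stochastic encoding and the average error criterion do not remove the gap.
3. Theorem 3, the group-theoretic ingredient, restricts the size of a set carrying two almost commuting, expanding, approximate actions of a Kazhdan group.

We impose no covertness constraint, and we do not settle the question for the Hamming metric.

### B. Related Work & Comparisons

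**Arbitrarily varying channels:** The model is due to Blackwell, Breiman and Thomasian [2]. Csiszár and Narayan [3] treated constrained jammers who do not see the codeword. Without constraints, Ahlswede [4] studied the existence of capacity under maximal error and related it to zero-error capacity, where products of codes give convergence. For constrained omniscient jammers, Wang, Budkuley, Bogdanov and Jaggi [5] characterized when positive rates are possible.

**Shared keys:** A short secret key leads to single-letter capacity formulas against omniscient jammers [6], [7]. The oscillation found here belongs to the keyless problem.

**Optimistic and pessimistic capacity:** The distinction is discussed in [8] and developed in [9], [10]. Nonstationary channels separate the two notions easily. We know of no earlier separation, at vanishing error probability, for a fixed memoryless channel with an additive constraint.

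**Rate versus distance:** The binary linear programming bounds were improved in 2026; see [11] and its references. Such bounds do not address convergence. Theorem 1 shows that no argument valid for all finite metrics can establish it.

**Tools:** The idea that almost-automorphisms of an expanding approximate action of a Kazhdan group cluster into a finite group is due to Kun and Thom [12]. We prove the version we need. We also use the stability theorem of Becker and Chapman [13], the Friedgut–Kalai–Naor (FKN) theorem [14], decorrelation by random conditioning [15], [16], and distance amplification by expanders [17]. The new step is a single distance constraint that forces every nearly optimal code to carry the group actions.

### C. Organization

Section II gives the model. Section III states the results and the published facts we use. Sections IV, V and VI prove Theorems 1, 2 and 3. Section VII lists open questions, and two technical claims are proved in the appendices.

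## II. Model

Logarithms are binary and $[n]=\{1,\dots,n\}$. For a subset $A$ of $[n]$ or of $[n]^2$, let $\mu(A)=|A|/n$. We write $\langle f\rangle$ for the average of a function on $[n]$, and $\langle\mathcal E\rangle$ for the fraction of coordinates at which a condition $\mathcal E$ holds. The normalized Hamming distance between strings, or between maps on $[n]$, is $d_H$. All constants in $O(\cdot)$ are absolute.

**Channel:** There are finite input, state and output alphabets, a function $y=W(x,s)$ applied to each coordinate, a state cost $\ell(s)\ge0$, and a budget $\Delta$.

**Encoder:** Alice maps a uniformly distributed message to an input $\mathbf X$ of length $n$. She may use private randomness.

**Jamming function:** James knows the code and sees $\mathbf X$. He chooses, possibly at random, states with $\sum_i\ell(s_i)\le\Delta n$.

**Decoder:** Bob applies a deterministic function to the output.

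**Probability of decoding error:** This is averaged over the message and maximized over jamming functions. Let $M^*(n,\epsilon)$ be the largest number of messages for which it can be made at most $\epsilon$.

**Capacities:** The pessimistic and optimistic capacities are
$$\underline C=\lim_{\epsilon\downarrow0}\liminf_{n\to\infty}\tfrac1n\log M^*(n,\epsilon),\qquad 
\overline C=\lim_{\epsilon\downarrow0}\limsup_{n\to\infty}\tfrac1n\log M^*(n,\epsilon).$$

**Codes in a metric space:** For a finite metric space $(\Sigma,d)$, put $d(\mathbf x,\mathbf x')=\sum_i d(x_i,x'_i)$. Let $A(n,\Delta)$ be the largest size of a subset of $\Sigma^n$ whose distinct elements are at distance greater than $\Delta n$.

## III. Main Results

Let $\mathcal N$ be the set of integers in $\bigcup_{k\ge0}[\frac54 2^k,\frac74 2^k]$.

### A. Oscillation of the optimal rate

**Theorem 1.** *For every $B>0$ there are a finite metric space $(\Sigma,d)$ with rational distances and numbers $R_0$ and $0<\Delta_0<\Delta_1$ such that, for every $\Delta\in[\Delta_0,\Delta_1]$:*

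1. *(Converse) $\frac1n\log A(n,\Delta)\le R_0$ for all sufficiently large $n\in\mathcal N$.*
2. *(Achievability) $\frac1n\log A(n,\Delta)\ge R_0+B$ for $n=2^{60k}$ and all sufficiently large $k$.*

**Theorem 2.** *For every $B>0$ there are a channel and a state cost such that, for every budget in an interval of positive length and every $\epsilon\in[0,\frac12)$,*
$$\limsup_{n\to\infty}\tfrac1n\log M^*(n,\epsilon)\ \ge\ B+\liminf_{n\to\infty}\tfrac1n\log M^*(n,\epsilon).$$
*In particular, $\overline C\ge\underline C+B$.*

### B. Sizes of approximate group actions

Throughout, $\Gamma=\mathrm{SL}_4(\mathbb F_{16}[T])$. For a finite symmetric generating multiset $S$, let $\lambda(S)$ be the supremum of $\|\mathbb E_{s\in S}\rho(s)\|$ over unitary representations $\rho$ of $\Gamma$ with no nonzero invariant vector.

**Theorem 3.** *There is an absolute rational constant $\kappa\in(0,1/25]$ with the following property. Suppose $\lambda(S)\le1/3$. For each $m$, let $\alpha,\beta:\Gamma\to\mathrm{Sym}(n_m)$ be maps such that:*

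1. *For all fixed $g,h\in\Gamma$, the distances $d_H(\alpha_{gh},\alpha_g\alpha_h)$, $d_H(\beta_{gh},\beta_g\beta_h)$ and $d_H(\alpha_g\beta_h,\beta_h\alpha_g)$ tend to zero as $m\to\infty$.*
2. *For each $\pi\in\{\alpha,\beta\}$ and each $A\subseteq[n_m]$ with $\kappa\le\mu(A)\le\frac12$, some $s\in S$ satisfies $\mu(\pi_s^{-1}A\setminus A)\ge\mu(A)/40$.*

*Then, for all large $m$, the group $\Gamma$ has a finite quotient of order between $0.95n_m$ and $1.05n_m$, and $n_m\notin\mathcal N$.*

### C. Published results used in the proofs

* **(F1)** The group $\Gamma$ is finitely presented [18]. It has property (T) [19], so a high power of a lazy generating multiset makes $\lambda(S)$ as small as we wish. Every subgroup of finite index contains the kernel of reduction modulo some nonzero polynomial [20].
* **(F2)** If $f:\{\pm1\}^L\to\{\pm1\}$ has Fourier weight at least $1-\delta$ in degree one, then $f$ differs from some $\pm x_i$ on a fraction $O(\delta)$ of inputs [14].
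* **(F3)** Let $G$ be a finite group, and let $\rho:G\to\mathrm{Sym}(n)$ satisfy $d_H(\rho(gh),\rho(g)\rho(h))\le\delta$ for all $g,h$. Then $G$ acts on some $[n']$, with $n\le n'\le(1+O(\delta))n$, so that each $g$ agrees with $\rho(g)$ on all but $O(\delta)n$ points of $[n]$ [13].
* **(F4)** If a subset of $\Omega^L$ has density at least $2^{-D}$, then a uniform string can be moved into it by changing at most $\sqrt{LD/2}$ entries on average. This follows from the bounded differences inequality [21].
* **(F5)** Over an alphabet of size $Q$, there is a code of length $n$, Hamming distance at least $\delta n$, and size at least $Q^{(1-\delta)n}2^{-n}$. This is Gilbert's greedy bound.

## IV. Proof of Theorem 1

The metric combines three terms. The first forces a nearly optimal code to contain pairs of codewords that activate any chosen test. The second consists of those tests, which force an approximate action of $\Gamma\times\Gamma$ on the coordinates. The third forces both factors to expand.

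### A. Construction of the metric

Put $\gamma=\kappa/4\le1/100$, and fix $S$ with $\lambda(S)\le\gamma/2$. In $\Gamma\times\Gamma$, let $S_1=S\times\{1\}$ and $S_2=\{1\}\times S$. Choose increasing finite symmetric sets $F_m$ that contain $1$, $S_1$ and $S_2$ and exhaust $\Gamma\times\Gamma$. We construct one metric for each $m$ and show that some $m$ works. Write $F=F_m$.

A *pattern* is an element of $\{+1,-1,*\}^2\times\{0,1\}$. A *test* is a triple $(g,k,\Psi)$ with $g,k,gk\in F$ and $\Psi$ a set of ordered pairs of patterns. Number the tests $(g_t,k_t,\Psi_t)$ by $t=2,\dots,J$. The remaining parameters are chosen in the order shown.

| Symbol | Choice |
|---|---|
| $\eta,\ p,\ \nu$ | $\eta=1/m,\quad p=2J+1,\quad \nu=1/(4p)$ |
| $\omega$ | $\eta/(5\lvert F\rvert^2p^2)$ |
| $K_1$ | $128\lvert F\rvert m^2$ |
| $K_2$ | an integer with $\sqrt{\lvert F\rvert(K_1+1)/K_2}\le\omega\nu/2$ |
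| $\theta$ | a positive rational with $(K_2\log p+2K_1)\theta\le\gamma\omega/4$ |
| $C$ | the constant of Claim 1 below |
| $b$ | an integer with $\gamma b\ge C+2B+4$ |
| $N_1,\ N_2,\ a$ | $N_1=K_1b,\quad N_2=K_2b,\quad a=N_2\log p+2N_1$ |
| $R_0$ | $a+(1-2\gamma)b$ |

**Alphabet:** A *cell* is a tuple
$$(r,u_1,u_2,v)\in\mathbb Z_p^{N_2}\times\{\pm1\}^{N_1}\times\{\pm1\}^{N_1}\times\{0,1\}^b.$$
We call $r$ its *dial*. A letter of $\Sigma$ consists of one cell for each $g\in F$, together with a tag from $[L]$, where $L$ is fixed in Subsection E. The cell indexed by the identity is the *source* cell. The *payload* of a word consists of the entries $u_1,u_2,v$ of all its cells.

**Comparing two letters:** Compare their $g$-th cells, $(r,u_1,u_2,v)$ and $(r',u'_1,u'_2,v')$, as follows.

* Let $z_{j,g}=+1$ if $d_H(u_j,u'_j)\le\frac14$, let $z_{j,g}=-1$ if $d_H(u_j,u'_j)\ge\frac34$, and let $z_{j,g}=*$ otherwise.
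* Let $e_g=\mathbb 1[v\ne v']$. The pattern of the two cells is $P_g=(z_{1,g},z_{2,g},e_g)$.
* The *mode* $\tau_g$ is $1$ if one of the values $1,-1$ fills at least a fraction $1-\nu$ of the entries of $r'-r$. It is $t\in\{2,\dots,J\}$ if one of $t,-t$ fills at least a fraction $\frac34$. Otherwise it is $0$.

Let $\mathrm{hit}=1$ if $\mathbb E_{s\in S_j}e_s\ge\gamma/2$ for both $j=1,2$, and let $\mathrm{hit}=0$ otherwise. Every quantity defined here is symmetric in the two letters.

**Metric:** Put $\phi=\phi_{\rm dial}+\phi_{\rm test}+\phi_{\rm base}$, where
$$\phi_{\rm dial}=\sum_{k\in F}\big(\mathbb 1[\tau_k=1]-\mathbb 1[\tau_1=1]\big),$$
$$\phi_{\rm test}=\sum_{t=2}^J\mathbb 1[\tau_1=t]\Big(\mathbb 1\big[\tau_{k_t}=t,\ (P_{g_tk_t},P_{k_t})\in\Psi_t\big]-\mathbb 1\big[\tau_{k_t^{-1}}=t,\ (P_{g_t},P_1)\in\Psi_t\big]\Big),$$
$$\phi_{\rm base}=\omega\,\mathbb 1[\text{the source cells differ in }(r,u_1,u_2)]+\theta\,\mathrm{hit}.$$
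Let $H=3(|F|+3)$. Define $d=1+\phi/H$ on distinct letters and $d=0$ on equal letters. Since $|\phi|\le|F|+3$, all nonzero distances lie in $[\frac23,\frac43]$, so $d$ is a metric. Set
$$\Delta_0=1+\theta(1-3\gamma)/H,\qquad \Delta_1=1+\theta(1-\tfrac52\gamma)/H.$$
For a pair of words, the comparisons above become functions of the coordinate $i\in[n]$.

### B. Converse: enforcing each test separately

In Subsections B–D, assume $n\ge1/\gamma$, and let $\mathcal C\subseteq\Sigma^n$ have minimum distance greater than $\Delta_0n$ and size at least $2^{R_0n}$. The inequality $d\le1+\phi/H$ holds for all pairs of letters. Hence distinct codewords satisfy
$$\langle\phi\rangle>\theta(1-3\gamma).\tag{1}$$

**Claim 1.** *There is $C>0$, depending only on $p$, $|F|$ and $\gamma\theta$, such that every set of more than $2^{Cn}$ words contains two distinct words with $\sum_{k\in F}\langle\tau_k=1\rangle\le\gamma\theta$.*

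The proof is in Appendix A. Since $C$ does not depend on $b$ or $L$, the order of our choices is legitimate.

**Lemma 1.** *Any set of more than $2^{Cn}$ codewords with the same source $(r,u_1,u_2)$-string contains a pair with $\langle\mathrm{hit}\rangle\ge1-4\gamma$. In particular, at most $2^{Cn}$ codewords share both this string and all their $v$-entries.*

*Proof.* Take the pair from Claim 1. It has $\tau_1=0$ everywhere, so $\phi_{\rm test}=0$ and $\langle\phi\rangle\le\gamma\theta+\theta\langle\mathrm{hit}\rangle$. Apply (1). If all $v$-entries agree, then $\mathrm{hit}=0$ everywhere, which gives the last statement. ∎

Put $D=(|F|(2N_1+b)+C+1)n$. Call a payload *rich* if the source dial strings of the codewords carrying it have density at least $2^{-D}$ in $\mathbb Z_p^{N_2n}$. By Lemma 1, the number of codewords whose payload is not rich is at most
$$2^{|F|(2N_1+b)n}\cdot p^{N_2n}2^{-D}\cdot2^{Cn}\le|\mathcal C|/2.\tag{2}$$

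**Lemma 2 (Stationarity).** *For any two rich payloads and any test $(g,k,\Psi)$,*
$$\big|\langle(P_{gk},P_k)\in\Psi\rangle-\langle(P_g,P_1)\in\Psi\rangle\big|\le\eta.$$
*In particular, the empirical distributions of $P_k$ and $P_1$ are within $\eta$ in total variation.*

*Proof.* Let $w,w'$ be the payloads and $t$ the number of the test. Choose $\mathbf R\in\mathbb Z_p^{N_2n}$ uniformly. For $h\in\mathbb Z_p$, let $\mathbf R+h$ be obtained by adding $h$ to every entry. Let $\mathbf x^h$ be a codeword whose source dial string is nearest to $\mathbf R+h$, among those with payload $w'$ if $h=t$ and among those with payload $w$ otherwise.

We have $D\le2|F|(K_1+1)bn$. By (F4), each of these approximations changes at most $\omega\nu N_2n/2$ entries on average. We can therefore fix $\mathbf R$ so that, outside a fraction $p\omega$ of coordinates, all $p$ source dials differ from their targets in at most $\nu N_2/2$ entries.

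For each $h$, the words $\mathbf x^h,\mathbf x^{h+1}$ are then distinct and satisfy $\langle\tau_1\ne1\rangle\le p\omega$. Thus $\langle\phi_{\rm test}\rangle\le p\omega$, and also $\langle\phi_{\rm base}\rangle\le2\omega$. By (1),
$$\sum_{k'\in F}\langle\tau_{k'}\ne1\rangle=|F|\langle\tau_1\ne1\rangle-\langle\phi_{\rm dial}\rangle\le2|F|p\omega.$$
So, outside a set $E$ of coordinates with $\mu(E)\le2|F|p^2\omega$, all $p$ consecutive pairs have mode $1$ in every cell.

Fix a cell at a coordinate outside $E$. From $\mathbf x^h$ to $\mathbf x^{h+1}$, its dial changes by some $\sigma_h\in\{\pm1\}$ in all but a fraction $\nu$ of its entries. At least a fraction $1-p\nu=\frac34$ of the entries follow all $p$ changes. Going around the cycle gives $\sum_h\sigma_h\equiv0\pmod p$. Since $p$ is odd, all the $\sigma_h$ are equal. Hence $\mathbf x^0,\mathbf x^t$ have mode $t$ in every cell outside $E$. In particular, they are distinct.

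For this pair, outside $E$, we have $\phi_{\rm dial}=0$ and
$$\phi_{\rm test}=\psi:=\mathbb 1[(P_{gk},P_k)\in\Psi]-\mathbb 1[(P_g,P_1)\in\Psi].$$
Inequality (1) now gives $\langle\psi\rangle\ge-2\omega-(|F|+2)\mu(E)\ge-\eta$. Applying the same argument to the complement of $\Psi$ gives the reverse bound. The last statement is the case $g=1$. ∎

### C. Converse: extracting permutations

Put $D'=(|F|b+C+2)n\le2|F|bn$. Call $\mathbf v\in(\{0,1\}^b)^n$ *dense* if the source $(u_1,u_2)$-strings of the rich payloads with source $v$-string $\mathbf v$ have density at least $2^{-D'}$. By Lemma 1, at most
$$2^{|F|bn}\cdot2^{an-D'}\cdot2^{Cn}\le|\mathcal C|/4$$
codewords have a rich payload and a source $v$-string that is not dense. With (2), at least $|\mathcal C|/4$ codewords have a rich payload and a dense source $v$-string.

Choose $\mathbf U\in\{\pm1\}^{2N_1n}$ uniformly, and view it as $2n$ blocks of length $N_1$. For $c=(c_1,c_2)\in\{\pm1\}^{2\times n}$, let $\mathbf Uc$ be obtained by multiplying each block by the corresponding sign. For dense $\mathbf v$, let $w_{\mathbf v}(c)$ be a rich payload with source $v$-string $\mathbf v$ whose source $(u_1,u_2)$-string is nearest to $\mathbf Uc$. Let $n\varepsilon_{\mathbf v}(c)$ be the number of blocks in which more than $N_1/8$ entries are changed.

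By (F4) and the choice of $K_1$, we have $\mathbb E_{\mathbf U}\mathbb E_c\,\varepsilon_{\mathbf v}(c)\le\eta$. By Markov's inequality, we can fix $\mathbf U$ so that at least $|\mathcal C|/8$ codewords have a rich payload and a source $v$-string in
$$\mathcal V=\{\mathbf v\text{ dense}:\ \mathbb E_c\,\varepsilon_{\mathbf v}(c)\le2\eta\}.$$
Among these codewords, fix a set $\mathcal C'$ with a common source $(r,u_1,u_2)$-string and
$$|\mathcal C'|\ge2^{(1-2\gamma)bn}/8.\tag{3}$$

Let $\mathbf v,\mathbf v'\in\mathcal V$, and let $c,c'$ each be uniform, with an arbitrary coupling. Then the pair $(w_{\mathbf v}(c),w_{\mathbf v'}(c'))$ satisfies
$$\mathbb E\langle z_{j,1}\ne c_jc'_j\rangle\le4\eta.\tag{4}$$

**Lemma 3.** *There are permutations $\pi_{j,g}$ of $[n]$, for $j=1,2$ and $g\in F$, with the following property. For all $\mathbf v,\mathbf v'\in\mathcal V$ and $\zeta\in\{\pm1\}^{2\times n}$, the pair $(w_{\mathbf v}(c),w_{\mathbf v'}(c\zeta))$ satisfies*
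$$\mathbb E_c\langle z_{j,g}\ne\zeta_j\circ\pi_{j,g}\rangle=O(\eta).\tag{5}$$
*Moreover, $\pi_g:=\pi_{1,g}$ satisfies $d_H(\pi_{gk},\pi_g\pi_k)=O(\eta)$ whenever $g,k,gk\in F$.*

*Proof.* Fix a reference payload $w^0=w_{\mathbf v^0}(c^0)$ with $\mathbf v^0\in\mathcal V$ and $\varepsilon_{\mathbf v^0}(c^0)\le2\eta$. Fix $j$ and $g$. Let $y_{\mathbf v}(c)\in\{\pm1\}^n$ be the string $z_{j,g}$ of the pair $(w^0,w_{\mathbf v}(c))$, with each $*$ replaced by $+1$.

Consider the three payloads $w^0$, $w_{\mathbf v}(c)$ and $w_{\mathbf v'}(c')$. Each pair among them has $\mathbb E\langle z_{j,1}=*\rangle\le4\eta$, and hence $\mathbb E\langle z_{j,g}=*\rangle\le5\eta$ by Lemma 2. At a coordinate where none of the three comparisons is $*$, the triangle inequality shows that their product is $+1$. So the pair $(w_{\mathbf v}(c),w_{\mathbf v'}(c'))$ satisfies
$$\mathbb E\langle z_{j,g}\ne y_{\mathbf v}(c)y_{\mathbf v'}(c')\rangle\le15\eta.\tag{6}$$
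Together with (4) and Lemma 2, this gives
$$\mathbb E\langle y_{\mathbf v}(c)y_{\mathbf v'}(c')\rangle=\mathbb E\langle c_jc'_j\rangle+O(\eta).\tag{7}$$

Take $\mathbf v=\mathbf v'=\mathbf v^0$. Let $c'_j$ be a $\varrho$-correlated copy of $c_j$, and resample the other row independently. Let $W_l$ be the Fourier weight on sets of size $l$ contained in row $j$, averaged over the $n$ Boolean functions $c\mapsto y_{\mathbf v^0}(c)(i)$. Then (7) reads
$$\sum_lW_l\varrho^l=\varrho+O(\eta).$$
Taking $\varrho=0$ gives $W_0=O(\eta)$. Taking $\varrho=\frac12$ gives $\frac12\le\frac12W_1+\frac14(1-W_1)+O(\eta)$, so $W_1\ge1-O(\eta)$.

Apply (F2) to each of these functions. When nearly all of a function's weight lies in row $j$, the variable supplied by (F2) lies in that row. For the other functions, choose any variable in row $j$. We obtain a map $\pi_{j,g}:[n]\to[n]$ and signs $\sigma\in\{\pm1\}^n$ with
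$$\mathbb E_c\,d_H\big(y_{\mathbf v^0}(c),\ \sigma\cdot(c_j\circ\pi_{j,g})\big)=O(\eta).$$
Equation (7) with $c'=c$ extends this estimate to every $\mathbf v\in\mathcal V$. Now (6) gives (5).

Next take $\zeta_j=+1$ on the image of $\pi_{j,g}$ and $-1$ elsewhere. By (4), (5) and Lemma 2, the image misses only $O(\eta)n$ points. Changing $O(\eta)n$ values therefore makes $\pi_{j,g}$ a permutation, and (5) still holds.

Finally, let $\zeta_1$ be arbitrary and put $\zeta_2=\zeta_1\circ\pi_{1,g}$. By (4) and (5), $\mathbb E\langle z_{1,g}\ne z_{2,1}\rangle=O(\eta)$. Lemma 2 gives $\mathbb E\langle z_{1,gk}\ne z_{2,k}\rangle=O(\eta)$, and (5) yields
$$d_H(\zeta_1\circ\pi_{1,gk},\ \zeta_1\circ\pi_{1,g}\pi_{2,k})=O(\eta).$$
Averaging over uniform $\zeta_1$ gives $d_H(\pi_{1,gk},\pi_{1,g}\pi_{2,k})=O(\eta)$. The case $g=1$, together with $d_H(\pi_{1,1},\mathrm{id})=O(\eta)$ from (4) and (5), shows that $d_H(\pi_{1,k},\pi_{2,k})=O(\eta)$. The last assertion follows. ∎

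### D. Converse: expansion

**Lemma 4.** *If $m$ exceeds an absolute constant, then for $j=1,2$ and every $A\subseteq[n]$ with $\kappa\le\mu(A)\le\frac12$,*
$$\mathbb E_{s\in S_j}\,\mu(\pi_s^{-1}A\setminus A)\ge\mu(A)/40.$$

*Proof.* Let $I\subseteq A$ have size $\lceil3\gamma n\rceil$. By (3), at least $2^{\gamma bn}/8>2^{Cn}$ words of $\mathcal C'$ have source $v$-strings that agree outside $I$. By Lemma 1, two of them, $\mathbf x$ and $\mathbf x'$, satisfy $\langle\mathrm{hit}\rangle\ge1-4\gamma$. Let $\mathbf v,\mathbf v'\in\mathcal V$ be their source $v$-strings.

Take $\zeta_1=-1$ on $I$ and $+1$ elsewhere, and consider $(w_{\mathbf v}(c),w_{\mathbf v'}(c\zeta))$. By (4), $\mathbb E\langle e_1=1,\ z_{1,1}\ne-1\rangle=O(\eta)$. Lemma 2 gives the same bound for $\mathbb E\langle e_s=1,\ z_{1,s}\ne-1\rangle$. By (5), on average over $c$,
$$\mu(\{e_s=1\}\setminus\pi_s^{-1}I)=O(\eta).\tag{8}$$

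The payload of $\mathbf x$ and the payload $w_{\mathbf v}(c)$ are rich and have the same source $v$-string. By Lemma 2, their $v$-strings in cell $s$ differ in at most $\eta n$ coordinates. The same holds for $\mathbf x'$ and $w_{\mathbf v'}(c\zeta)$. Thus (8) also holds for the pair $(\mathbf x,\mathbf x')$.

At least $(\frac12-4\gamma)n$ coordinates outside $A$ have $\mathrm{hit}=1$. Hence
$$\mathbb E_{s\in S_j}\,\mu(\pi_s^{-1}I\setminus A)\ge\tfrac\gamma2\big(\tfrac12-4\gamma\big)-O(\eta)\ge\gamma/5.$$
Since $\mu(A)\ge4\gamma$ and $\lceil3\gamma n\rceil\le4\gamma n$, the set $A$ contains at least $\mu(A)/(8\gamma)$ disjoint choices of $I$. Summing over them proves the lemma. ∎

Suppose now that part 1 of Theorem 1 fails at $\Delta_0$ for every $m$. For each $m$, choose an offending length $n_m\in\mathcal N$ with $n_m\ge1/\gamma$. Put $\alpha_g=\pi_{(g,1)}$ and $\beta_g=\pi_{(1,g)}$, using arbitrary permutations for indices outside $F_m$. Lemmas 3 and 4 verify the hypotheses of Theorem 3, after finitely many $m$ are discarded. Therefore $n_m\notin\mathcal N$ for large $m$, a contradiction.

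So part 1 holds at $\Delta_0$ for some $m$, and by monotonicity it holds for all $\Delta\ge\Delta_0$.

### E. Achievability

Let $\xi=\gamma\theta/(4H)$, and fix the tag alphabet so that $\xi\log L\ge a+b+1$.

**Coordinates:** The group $G=\mathrm{SL}_4(\mathbb F_{16^k})$ is a quotient of $\Gamma$. Its order $n_0$ is less than $2^{60k}$ and equals $(1-o(1))2^{60k}$. Index the coordinates by $G$, and let $\Gamma\times\Gamma$ act on them by $(g,h)\cdot i=gih^{-1}$.

**Codebook generation:** By (F5), choose a code for the $(r,u_1,u_2)$-strings with relative Hamming distance $\theta/\omega$, and a code for the $v$-strings with relative Hamming distance $\gamma$. Their product consists of strings $X$ of cells. Since $a\theta/\omega\le\gamma b/4$, its rate is at least
$$a(1-\theta/\omega)+b(1-\gamma)-2\ \ge\ R_0+\tfrac34\gamma b-2\ \ge\ R_0+B+1.$$

**Encoder:** At coordinate $i$, put $X(g\cdot i)$ in cell $g$. Assign tag strings so that any two agree in at most $\xi n_0$ coordinates. This is possible by (F5) and the choice of $L$.

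**Analysis:** Every pair of codewords satisfies $P_g(i)=P_1(g\cdot i)$ and $\tau_g(i)=\tau_1(g\cdot i)$. Thus $\langle\phi_{\rm dial}\rangle=0$. In test $t$, the positive term at $i$ equals the subtracted term at $k_t\cdot i$. Thus $\langle\phi_{\rm test}\rangle=0$ as well.

Consider two distinct codewords. If their source $(r,u_1,u_2)$-strings differ, then $\langle\phi_{\rm base}\rangle\ge\theta$. Otherwise their source $v$-strings differ on a set $I$ with $\mu(I)\ge\gamma$. Each factor of $\Gamma\times\Gamma$ acts transitively. So $i\mapsto\mathbb E_{s\in S_j}\mathbb 1_I(s\cdot i)$ has mean $\mu(I)$ and variance at most $\lambda(S)^2\mu(I)$. By Chebyshev's inequality, it falls below $\gamma/2$ on at most a fraction $4\lambda(S)^2/\gamma\le\gamma$ of the coordinates. Hence $\langle\mathrm{hit}\rangle\ge1-2\gamma$.

In both cases $\langle\phi\rangle\ge\theta(1-2\gamma)$. At most a fraction $\xi$ of the letters coincide, so
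$$\frac{d(\mathbf x,\mathbf x')}{n_0}\ge1+\frac{\theta(1-2\gamma)}H-\frac43\xi=1+\frac{\theta(1-\frac73\gamma)}H>\Delta_1.$$
Pad with a fixed letter to length $2^{60k}$. This changes the rate and the relative distance by $o(1)$, which proves part 2. ∎

## V. Proof of Theorem 2

Take $(\Sigma,d)$ and $\Delta$ from Theorem 1. Let the input alphabet be $\Sigma$, and let the state and output alphabets be $\Sigma^2$. Define
$$W\big(x,(s,s')\big)=\begin{cases}(s,s')&\text{if }x\in\{s,s'\},\\(x,x)&\text{otherwise,}\end{cases}\qquad\ell(s,s')=d(s,s').$$

Two words can produce a common output if and only if $d(\mathbf x,\mathbf x')\le\Delta n$. In one direction, use the states $(x_i,x'_i)$. In the other, the output always contains the input letter. So at a coordinate where $x_i\ne x'_i$, a common output forces the state to consist of these two letters. In particular, $M^*(n,\epsilon)\ge A(n,\Delta)$.

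Now take a code with $M$ messages and error probability at most $\epsilon$. Call an input *safe* if all outputs that James can produce from it are decoded alike. On an unsafe input, James chooses uniformly between two state sequences that lead to different decisions. Bob then errs with probability at least $\frac12$.

Thus, with probability at least $1-2\epsilon$, the input is safe and is decoded correctly. At least $(1-2\epsilon)M$ messages have such an input, and these inputs have disjoint sets of outputs. Hence
$$A(n,\Delta)\le M^*(n,\epsilon)\le A(n,\Delta)/(1-2\epsilon),$$
and Theorem 1 completes the proof. ∎

**Remark 1.** For deterministic codes under the classical maximal error criterion, the state sequence may depend on the message. The optimal size is then exactly $A(n,\Delta)$, so the separation holds whether James is oblivious, myopic or omniscient.

## VI. Proof of Theorem 3

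Write $n=n_m$. Throughout, $m$ is large and $\kappa$ is a sufficiently small absolute constant. A permutation moves as many points into a set as out of it. So hypothesis 2 implies, for every $A\subseteq[n]$ and $\pi\in\{\alpha,\beta\}$,
$$\min\{\mu(A),1-\mu(A)\}\le\max\Big\{\kappa,\ 40\max_{s\in S}\mu(\pi_s^{-1}A\setminus A)\Big\}.\tag{9}$$

### A. A finite group of approximate symmetries

Identify a partial injection $f$ of $[n]$ with its graph, and put
$$\partial f=\max_{s\in S}\mu(\alpha_sf\alpha_s^{-1}\,\triangle\,f).$$
Then $\partial(f^{-1})=\partial f$, and both $\partial(ff')$ and $\partial(f\cap f')$ are at most $\partial f+\partial f'$. Applying (9) to the domain of $f$ gives
$$\partial f\le\kappa/40\quad\Longrightarrow\quad\mu(f)\le\kappa\ \text{ or }\ \mu(f)\ge1-\kappa.\tag{10}$$

**Claim 2.** *For every $\varepsilon>0$ and all large $m$, every partial injection $f$ has a partial injection $f'$ with $\partial f'\le\varepsilon$ and $\mu(f\triangle f')\le64\,\partial f+\varepsilon$.*

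The proof is in Appendix B. Put $\delta=\kappa/100$. Let $\mathcal G$ consist of the partial injections with $\partial f\le\delta$ and $\mu(f)\ge\frac12$. By (10), each has $\mu(f)\ge1-\kappa$.

For $f,f'\in\mathcal G$, write $f\sim f'$ if $\mu(f\cap f')\ge\frac12$. By (10), this implies $\mu(f\cap f')\ge1-\kappa$, so $\sim$ is an equivalence relation. By Claim 2 with $\varepsilon=\delta/3$, every class has a representative with $\partial f\le\delta/3$. Call such representatives *good*.

Products of two or three good representatives belong to $\mathcal G$. If $f\sim f'$ and $g\sim g'$, then $fg\cap f'g'$ contains $(f\cap f')(g\cap g')$, which has measure at least $1-2\kappa$. So composition of good representatives defines an associative product on classes, and $[f][g]=[fg]$ whenever $f,g,fg\in\mathcal G$. The identity map and the partial inverses supply an identity and inverses. Thus $\mathcal G/{\sim}$ is a finite group.

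By hypothesis 1, for fixed $g,h$ and large $m$, we have $\beta_g\in\mathcal G$ and $[\beta_g][\beta_h]=[\beta_{gh}]$. Since $\Gamma$ is finitely presented, the assignment $s\mapsto[\beta_s]$ extends, for large $m$, to a homomorphism on $\Gamma$. Let $G$ be its image.

For each $c\in G$, extend a good representative to a permutation $\rho(c)$. For all $c,c'\in G$ and $s\in S$,
$$d_H(\rho(cc'),\rho(c)\rho(c'))\le\kappa,\qquad d_H(\rho([\beta_s]),\beta_s)\le\kappa,\qquad d_H(\alpha_s\rho(c),\rho(c)\alpha_s)\le2\kappa.$$

### B. The coordinates are nearly a finite quotient

By (F3), $G$ acts on some $[n']$ with $n\le n'\le(1+O(\kappa))n$, each $c$ acting within $O(\kappa)$ of $\rho(c)$. Extend $\alpha_s$ and $\beta_s$ by the identity on the new points.

A union of $G$-orbits is invariant under each $\beta_s$ up to $O(\kappa)n$ points. By (9), either it or its complement has size $O(\kappa)n$. If all orbits had size less than $n'/3$, some union of orbits would have size between $n'/3$ and $2n'/3$, which is impossible. Hence there is an orbit $\mathcal O$ of size $(1-O(\kappa))n'$.

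Fix $s\in S$. For $i,j\in[n']$, put
$$Q(i,j)=\Pr_{c\in G}[\alpha_s(c\,i)=c\,j].$$
This matrix is doubly stochastic and $G$-invariant, and $\mathbb E_iQ(i,\alpha_si)\ge1-O(\kappa)$. So $\{(i,j):Q(i,j)>\frac12\}$ is a $G$-equivariant partial injection that agrees with $\alpha_s$ on all but $O(\kappa)n$ points. It sends some point of $\mathcal O$ into $\mathcal O$. It therefore restricts to an automorphism of the $G$-set $\mathcal O$.

Write $\mathcal O=G/K$. Its automorphism group $N_G(K)/K$ acts freely on it. If this action were not transitive, a union of its equal-sized orbits would have size between $|\mathcal O|/3$ and $|\mathcal O|/2$. That union would be invariant under each $\alpha_s$ up to $O(\kappa)n$ points, contradicting (9).

Thus $K$ is normal, and $G/K$ is a quotient of $\Gamma$ of order $(1\pm O(\kappa))n$. For small $\kappa$, this order lies between $0.95n$ and $1.05n$.

### C. Orders of finite quotients

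By (F1), every finite quotient of $\Gamma$ is a quotient of $\mathrm{SL}_4(\mathbb F_{16}[T]/(f))$ for some $f\ne0$. Reducing modulo the distinct prime factors $\mathfrak p$ of $f$ maps this group onto $\prod_{\mathfrak p}\mathrm{SL}_4(\mathbb F_{16^{\deg\mathfrak p}})$, and the kernel is a $2$-group. In characteristic two these factors are nonabelian simple groups, so every quotient of their product is a subproduct.

Since $|\mathrm{SL}_4(\mathbb F_q)|=q^{15}\prod_{j=2}^4(1-q^{-j})$, every finite quotient of $\Gamma$ has order
$$2^k\prod_{\mathfrak p\in\mathcal P}\prod_{j=2}^4\big(1-16^{-j\deg\mathfrak p}\big)$$
for an integer $k$ and a finite set $\mathcal P$ of distinct monic irreducible polynomials. Over all such polynomials, the Euler product is $\prod_{\mathfrak p}(1-16^{-j\deg\mathfrak p})=1-16^{1-j}$. So the double product lies between
$$(1-16^{-1})(1-16^{-2})(1-16^{-3})>0.93$$
and $1$. Therefore $0.88\cdot2^k<n<1.06\cdot2^k$, and $n\notin\mathcal N$. ∎

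## VII. Concluding Remarks

The optimal keyless rate of a memoryless channel with one jamming constraint can oscillate forever. A general theory of constrained AVCs must therefore specify which of the two capacities it describes. Moreover, no general procedure can turn good codes at infinitely many lengths into equally good codes at all large lengths.

Our alphabet is enormous, the parameter $m$ is obtained by compactness, and the gap $B$ is small compared with $R_0$. Two questions remain.

*(1) The Hamming metric.* Our construction rewards a difference in one cell and penalizes the same difference in another. The Hamming metric allows no such cancellation, and the existence of its limit remains open.

*(2) Myopic jammers under average error.* Theorem 2 concerns an omniscient jammer, and Remark 1 concerns maximal error. We do not know whether the rate can oscillate under average error when James has only a noisy view, as in [1].

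## Appendix A: Proof of Claim 1

Let $\mathbf X$ be uniform on the given set, and let $j_1,j_2,\dots$ be independent uniform elements of $[N_2]$. Let $\mathcal F_l$ consist of $j_1,\dots,j_l$ and the entries in these places of all $|F|n$ dials of $\mathbf X$. For each dial $r$, put
$$h_r(l)=\mathsf H\big(r(j_{l+1})\mid\mathcal F_l,j_{l+1}\big),\qquad I_r(l)=\mathsf I\big(r(j_{l+1});r(j_{l+2})\mid\mathcal F_l,j_{l+1},j_{l+2}\big),$$
where $\mathsf H$ is entropy and $\mathsf I$ is mutual information. Then $0\le h_r(l)\le\log p$ and $I_r(l)\le h_r(l)-h_r(l+1)$. So, for any $l_0$, there is $l<l_0$ for which the average of $I_r(l)$ over all dials is at most $(\log p)/l_0$.

Given $\mathcal F_l$, let $\mathbf X'$ be an independent copy of $\mathbf X$. Let $\sigma_r$ be the fraction of entries in which the two copies of dial $r$ agree. Its conditional mean is at least $1/p$. Its conditional variance is the average covariance of the agreement indicators at two places. By Pinsker's and Jensen's inequalities, the expectation of this variance is at most $\sqrt{I_r(l)}$.

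Mode $1$ requires $\sigma_r\le1/(4p)$. By Chebyshev's inequality, it has probability at most $2p^2\sqrt{I_r(l)}$. Hence
$$\mathbb E\sum_{k\in F}\langle\tau_k=1\rangle\le2|F|p^2\sqrt{(\log p)/l_0}.$$
Choose $l_0$ so that the right side is at most $\gamma\theta/2$. The sum is then at most $\gamma\theta$ with probability at least $\frac12$.

Put $C=l_0|F|\log p+2$. Given the places, the revealed entries take at most $p^{l_0|F|n}$ values. Thus $\Pr[\mathbf X=\mathbf X']\le p^{l_0|F|n}2^{-Cn}\le\frac14$, and a distinct pair with the required property exists. ∎

## Appendix B: Proof of Claim 2

For functions on $[n]^2$, use the norm $\|\chi\|^2=\frac1n\sum\chi(i,j)^2$. Let $U_g$ be the unitary operator induced by $(\alpha_g,\alpha_g)$, and let $\mathsf P=\mathbb E_{s\in S}U_s$. Put $\chi=\mathbb 1_f$, so that $\|\chi\|\le1$ and $\partial f=\max_s\|U_s\chi-\chi\|^2$.

For fixed $k\ge1$, let $\psi=\mathsf P^k\chi$. We first show that, uniformly in $f$ as $m\to\infty$,
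$$\|\psi-\chi\|\le2\sqrt{\partial f}+o(1),\qquad\max_{s\in S}\|U_s\psi-\psi\|\le2\cdot3^{-k}+o(1).\tag{11}$$

In a genuine unitary representation, let $\chi_1$ be the component of $\chi$ orthogonal to the invariant vectors. Since $\lambda(S)\le\frac13$,
$$\tfrac23\|\chi_1\|\le\max_s\|U_s\chi-\chi\|,\qquad\|\psi-\chi\|\le\tfrac43\|\chi_1\|,\qquad\|\mathsf P^k\chi_1\|\le3^{-k}.$$
These inequalities give (11) with no error terms.

Suppose (11) failed by a fixed amount along a sequence $f_m$. Pass to a subsequence on which the inner product of $U_g\chi$ and $\chi$ converges, to $\varphi(g)$, for every $g\in\Gamma$. Changing a permutation on $o(n)$ points changes its image of $\chi$ by $o(1)$ in norm, because $f$ is a partial injection. So hypothesis 1 shows that $\varphi$ is positive definite. It also shows that every norm in (11) converges to the corresponding norm in the unitary representation associated with $\varphi$. This contradicts the previous paragraph, and (11) follows.

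The function $\psi$ is nonnegative, with row and column sums at most one. Hence $f_\vartheta=\{\psi>\vartheta\}$ is a partial injection for each $\vartheta\in[\frac12,\frac34]$. On $f\triangle f_\vartheta$ we have $|\psi-\chi|\ge\frac14$, so
$$\mu(f\triangle f_\vartheta)\le16\|\psi-\chi\|^2\le64\,\partial f+o(1).$$

Choose $\vartheta$ uniformly in $[\frac12,\frac34]$. A point belongs to $f_\vartheta\triangle\alpha_sf_\vartheta\alpha_s^{-1}$ with probability at most $4|\psi-U_s\psi|$, and only if one of these two values exceeds $\frac12$. There are at most $2n$ such points. By the Cauchy–Schwarz inequality,
$$\mathbb E_\vartheta\,\partial f_\vartheta\le4\sqrt2\sum_{s\in S}\|U_s\psi-\psi\|\le12|S|\,3^{-k}+o(1).$$
Taking $k$ large, and then $m$ large, proves the claim. ∎
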